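\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathcal Z}
\newcommand{\oZ}{\mathring{\mathcal Z}}
\newcommand{\X}{\mathbf X}
\newcommand{\Iw}{\mathbf I}
\newcommand{\F}{\mathsf F}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathcal R}
\newcommand{\He}{\mathcal H}
\newcommand{\Dv}{\mathfrak D}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\rr}{\mathbf r}
\newcommand{\ee}{\mathbf e}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\ol}{\overline}
\newcommand{\Exp}{\operatorname{Exp}}

\begin{document}

\title[Semiinfinite Schubert varieties for affine Lie algebras]
{Local Intersection Cohomology of semiinfinite Schubert varieties for affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

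\section{Introduction}

\subsection{}
Let $G$ be a simple simply connected group with Lie algebra $\mathfrak g$. Feigin, Finkelberg, Kuznetsov and Mirkovi\'c \cite[\S6]{FFKM} showed that the IC sheaves of the closures of Schubert strata in the zastava spaces of $G$ are pointwise pure, with stalks given by the generic Kazhdan--Lusztig polynomials of \cite{L}. We extend this theorem from $\mathfrak g$ to the untwisted affine Lie algebra $\mathfrak g_{\rm aff}$.

The zastava spaces of $\mathfrak g_{\rm aff}$ are the flag Uhlenbeck spaces $\Z^\alpha$ of \cite{BFG}. They partially compactify the spaces of framed $G$-bundles on the $(x,y)$-plane with a parabolic structure along $y=0$. Prescribing the restriction of a parabolic bundle to the line $x=0$ defines Schubert strata, numbered by the affine Weyl group $W$. Our main result, Theorem~\ref{main}, computes all the IC stalks of their closures $\Z^\alpha_w$, for every $G$, $\alpha$ and $w$. In particular, the stalks are pure and vanish in odd degrees.

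\subsection{}
The answer has a feature absent in finite type. The numbers of points of open Richardson varieties no longer define an involution, however one rescales them (Corollary~\ref{naive}). The reason is that instantons can concentrate at arbitrary points of the line $x=0$, and the IC sheaf depends on their configuration. We record this dependence by symmetric functions in alphabets $X_1,X_2,\dots$, one for each instanton charge. Over this larger ring there is an involution $h\mapsto\ol h\,\Theta$ of the completed affine Hecke algebra, where $\Theta$ is an explicit ordered product over the positive coroots (Definition~\ref{theta}). Its Kazhdan--Lusztig polynomials $P^\alpha_{v,w}$ are Schur positive and describe the IC sheaves. Putting $X_n=1$ gives the stalks along the Schubert strata.

If $\alpha$ does not involve the affine simple coroot, $\Z^\alpha$ is a zastava space of $G$ and the $X_n$ do not occur. This is the case treated in \cite{FFKM}, and by their theorem our polynomials are then those of \cite{L}.

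\subsection{}
The case $w=1$, that is, the IC sheaf of $\Z^\alpha$ itself, is due to Finkelberg, Gaitsgory and Kuznetsov \cite{FGK} in type $A$, and to Braverman, Finkelberg and Gaitsgory \cite{BFG} in general. In finite type this case has been extended to parabolic subgroups \cite{BFGM} and to modular coefficients \cite{ADR}. On the algebraic side, double affine $R$-polynomials are studied in \cite{Mu,HP}, and a bar operation on the double affine Hecke algebra in \cite{DLM}; we do not compare these with $\Theta$. We know of no earlier computation of the IC sheaves of the varieties $\Z^\alpha_w$ for general $w$. Twisted affine and indefinite algebras are not treated here, and the coefficients have characteristic zero.

\subsection{}
Section 2 defines the polynomials. Section 3 constructs contracting transversal slices; they are of the same kind as the Richardson varieties of quasimaps used in finite type in \cite{Kat}. Section 4 counts their points by means of an Iwahori version of the affine Gindikin--Karpelevich formula. We derive it from the spherical formula \cite{BFK,BGKP}, from rank one functional equations in the spirit of \cite{Kap}, and from Macdonald polynomials. Section 5 concludes by the weight argument of Kazhdan and Lusztig \cite{KL}, carried out over a configuration space instead of a point.

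\section{Generic polynomials for an affine Lie algebra}

\subsection{}\label{not}
Let $\alpha_i$, $i\in I=I_f\sqcup\{0\}$, be the simple coroots of $\mathfrak g_{\rm aff}$. They span $\mathbb Z[I]=Q\oplus\mathbb Z\delta$, where $Q$ is the coroot lattice of $G$ and $\delta$ is the minimal imaginary coroot. We write $\alpha=\alpha^f+a\delta$, and $|\alpha|$ is the height. Normalize the invariant form on $Q$ so that short coroots have square length 2. Then $W=W_f\ltimes Q$, with translations $t_\lambda(\alpha)=\alpha+(\lambda|\alpha^f)\delta$. The longest element of $W_f$ is $w_0$.

Let $\He$ be the Hecke algebra of $W$ over $\mathbb Z[q^{\pm1/2}]$, with basis $H_w=q^{-\ell(w)/2}T_w$ and the usual bar involution. Its Bernstein elements $Y^\lambda$, $\lambda\in Q$, satisfy $Y^\lambda=H_{t_\lambda}$ for dominant $\lambda$. We have $\ol{Y^\lambda}=H_{w_0}^{-1}Y^{w_0\lambda}H_{w_0}$. The trivial character $T_i\mapsto q$ takes $Y^\lambda$ to $q^{|\lambda|}$.

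We use power series in central variables $z^\alpha$, $\alpha\in\N[I]$, and put $p=z^\delta$. Let $\R^\pm$ be the set of positive real coroots $\beta$ with $\pm\beta^f>0$. For $n\ge1$ let $\R_n$ be the set of positive coroots $\gamma$ of $G$ such that $\gamma+n\delta$ is a coroot, and let $r_n$ be the number of simple coroots in $\R_n$. Put
\begin{gather*}
\zeta^\pm=\sum_{\beta\in\R^\pm}z^\beta,\qquad
\chi_n^\pm=\sum_{\gamma\in\R_n}Y^{\pm\gamma},\qquad
\chi_n=\chi_n^++r_n+\chi_n^-,\\
\nu_n=\sum_{\gamma\in\R_n}q^{-|\gamma|},\qquad
m_n=r_n-(q-1)\nu_n\in q^{-1}\mathbb Z[q^{-1}].
\end{gather*}
The element $\chi_n$ is central in $\He$. For simply laced $G$ it is the character of the adjoint representation.

\subsection{}\label{psi}
For a reduced word $w=s_{i_1}\cdots s_{i_l}$ put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$ and
$$
\tau_w=\frac{H_{i_1}-z^{\beta_1}H_{i_1}^{-1}}{1-z^{\beta_1}}\cdots
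\frac{H_{i_l}-z^{\beta_l}H_{i_l}^{-1}}{1-z^{\beta_l}},\qquad
\Psi_w=\tau_wH_w^{-1}.
$$
These are the standard intertwiners; by the Yang--Baxter equation they do not depend on the word \cite{C1}. Let $\T_w(hz^\alpha)=H_whH_w^{-1}z^{w\alpha}$, and let the bar involution fix $z$. If $\ell(uw)=\ell(u)+\ell(w)$, then
\begin{equation}\label{cocycle}
\Psi_{uw}=\Psi_u\,\T_u(\Psi_w),\qquad
\ol{\Psi}_{(uw)^{-1}}=\ol\Psi_{w^{-1}}\,\T_w^{-1}(\ol\Psi_{u^{-1}}).
\end{equation}
Thus $\Psi_w$ is a product of series in $z^{\beta_1},\dots,z^{\beta_l}$ with constant term 1. As $\lambda$ goes deep into the dominant chamber, the coefficient of each power of $p$ in $\Psi_{t_{\pm\lambda}}$ stabilizes. The limit $\Psi_\pm$ is an ordered product over $\R^\pm$. We also have $\Psi_-=\lim\Psi_{w_0t_\lambda}$ and $\Psi_+=\Psi_{w_0}\T_{w_0}(\Psi_-)$.

\subsection{}
Let $\Lambda$ be the tensor product of the rings of symmetric functions in alphabets $X_1,X_2,\dots$ It has the basis $s_\bl=\prod_ns_{\lambda^{(n)}}(X_n)$, numbered by multipartitions. We write $X_n$ for $s_{(1)}(X_n)$. Set
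$$
\deg q^{1/2}=1,\qquad \deg s_\bl=|\bl|=\sum_n|\lambda^{(n)}|,\qquad \ol{s_\bl}=q^{-|\bl|}s_\bl .
$$
The plethystic exponential $\Exp$ takes sums to products. For a monomial $\mathsf m=q^jY^\lambda z^\alpha$, $\alpha\ne0$, we have $\Exp(\mathsf m)=(1-\mathsf m)^{-1}$ and $\Exp(X_n\mathsf m)=\sum_ls_{(l)}(X_n)\mathsf m^l$.

\subsection{Definition}\label{theta}
$$
\Theta=\Psi_+\cdot\Exp\Bigl((1-q^{-1})\Bigl[q\zeta^++\zeta^-+\sum_{n\ge1}(X_n\chi_n-q\chi_n^+-\chi_n^-)p^n\Bigr]\Bigr)\cdot\ol\Psi_-^{\,-1}.
$$
Define $\Theta_{v,u}=\sum_\gamma\Theta^\gamma_{v,u}z^\gamma$ by $H_v\Theta=\sum_u\Theta_{v,u}\ol{H_u}$. For fixed $v,\gamma$ only finitely many $u$ occur. The matrix $\Theta^0$ is unitriangular for the Bruhat order.

\subsection{Definition}\label{P}
The {\em generic polynomials} $P^\alpha_{v,w}\in\Lambda[q^{\pm1/2}]$, for $\alpha\in\N[I]$ and $v,w\in W$, are defined by induction on $|\alpha|$ and then on $\ell(v)$. We put $P^0_{w,w}=1$, and in all other cases
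$$
P^\alpha_{v,w}=-\Bigl(\sum_{(\gamma,u)\ne(0,v)}\Theta^\gamma_{v,u}P^{\alpha-\gamma}_{u,w}\Bigr)_{<0},
$$
where the subscript denotes the part of negative degree. Let $P_{v,w}=\sum_\alpha P^\alpha_{v,w}z^\alpha$.

When written in the basis $T_u$, the element $\Theta$ involves only integer powers of $q$. Hence
\begin{equation}\label{parity}
q^{(\ell(v)-\ell(w))/2}P^\alpha_{v,w}\in\Lambda[q^{\pm1}].
\end{equation}

\subsection{}\label{kappa}
We will need the series
$$
\kappa=q^{-1}(\zeta^++\zeta^-)+\sum_{n\ge1}\bigl((1-q^{-1})\nu_n+q^{-1}m_nX_n\bigr)p^n .
$$
All its terms have degree $\le-2$. The trivial character takes $\Psi_\pm$ to $\Exp((1-q^{-1})\zeta^\pm)$, takes $\chi_n^-$ to $\nu_n$, and takes $\chi_n^+$ to $\ol\nu_n$. Also $\ol m_n-q^{-1}m_n=(1-q^{-1})(\ol\nu_n+r_n+\nu_n)$. It follows that
\begin{equation}\label{triv}
\text{the trivial character takes $\Theta$ to }\Exp(\ol\kappa-\kappa).
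\end{equation}

\section{Schubert strata and transversal slices}

\subsection{}
Fix opposite Borel subgroups $B,B_-$, with unipotent radicals $N,N_-$ and $B\cap B_-=T$. Let $\Iw_+\subset G[[y^{-1}]]$ and $\Iw_-\subset G[y]$ be the preimages of $B$ and $B_-$. Let $\mathbf N$ be the prounipotent radical of $\Iw_+$. The Kashiwara flag scheme $\X=G((y^{-1}))/\Iw_-$ has a base point $o$. Its $\Iw_+$-orbits $\X^w$ have codimension $\ell(w)$, and $\X^1=\mathbf No\simeq\mathbf N$.

The thin flag variety $\F=\Iw_+\backslash G((y^{-1}))$ is the union of the right $\mathbf N$-orbits $\F_v\simeq\A^{\ell(v)}$ of the points $\dot v=\Iw_+v$. The quotient $\M=\Iw_+\backslash\X=\F/\Iw_-$ is the smooth stack of $G$-bundles on $\PP^1$ with flags at $0$ and $\infty$. Multiplication gives a map $\F\times\X\to\M$. We denote the isomorphism class of the image of $(\sigma,\mathsf x)$ by $[\sigma\mathsf x]\in W$. The maps $\F_v\to\M$ are smooth, since $\operatorname{Lie}\Iw_++\operatorname{Lie}\Iw_-=\mathfrak g((y^{-1}))$.

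\subsection{}\label{facts}
Let $\oZ^\alpha$ be the space of maps $\phi:\PP^1\to\X$ of degree $\alpha=\alpha^f+a\delta$ with $\phi(\infty)=o$. It is smooth, of finite type and of dimension $2|\alpha|$. It classifies $G$-bundles on $\PP^1_x\times\PP^1_y$ with $c_2=a$, framed along $x=\infty$ and $y=\infty$, together with a based $B_-$-reduction of degree $\alpha^f$ along $y=0$. We recall the following facts over $\mathbb C$ from \cite[\S\S2, 4--7, 9, 10]{BFG}; see also \cite[\S4]{BFK}.

a) The flag Uhlenbeck space $\Z^\alpha$ is the closure of $\oZ^\alpha$ in the product of the scheme of based quasimaps to $\X$ and the Uhlenbeck space $\mathfrak U^a_G$. It is an irreducible affine variety. It carries actions of $T$, of translations and dilations in $x$, and of dilations in $y$. For $l>0$ the dilation $(x,y)\mapsto(c^lx,cy)$ contracts $\mathfrak U_G^a$ to a point.

b) $\Z^\alpha$ is the disjoint union of the subvarieties $\oZ^{\alpha-\gamma-j\delta}\times\A^\gamma\times\operatorname{Sym}^j(\A^1\times\Gm)$. So its points are pairs $(\phi,D)$. The {\em defect} $D$ is an $\N[I]$-valued $0$-cycle on the plane whose values off $y=0$ are multiples of $\delta$. The underlying quasimap records $\phi$ and the projection of $D$ to the $x$-axis.

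c) There are morphisms $\pi:\Z^\alpha\to\A^\alpha$ and $\varpi:\Z^\alpha\to\operatorname{Sym}^a\A^1$. Here $\pi(\phi)$ is the pullback of the colored divisor $\X-\X^1$, and $\varpi(\phi)$ is the divisor of those $y$ for which the bundle is nontrivial on $\PP^1_x\times\{y\}$. A defect adds its projection to the corresponding axis; for $\varpi$ one takes the coefficient of $\alpha_0$.

d) Off $\pi(\xi)$, a point $\xi\in\Z^\alpha$ defines a map $x\mapsto n_\xi(x)o$ with $n_\xi(x)\in\mathbf N$. There is an \'etale {\em factorization} map $(\xi',\xi'')\mapsto\xi=\xi'*\xi''$ to $\Z^{\alpha'+\alpha''}$, defined on the open part of $\Z^{\alpha'}\times\Z^{\alpha''}$ where $\pi(\xi')$ and $\pi(\xi'')$ are disjoint. It adds defects. The function $n_\xi n_{\xi'}^{-1}$ is regular near $\pi(\xi')$, and $n_\xi n_{\xi''}^{-1}$ is regular near $\pi(\xi'')$, also in families.

e) By the description of stalks in \cite[\S16]{BFG}, the lowest cohomology sheaf of the IC complex of $\Z^\alpha$ has rank one at every point.

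By e) the normalization map is a homeomorphism, so we replace $\Z^\alpha$ by its normalization. Let $\Dv=\varinjlim\operatorname{Sym}^a\A^1$, where the transition maps add the point $0$. The points of $\Dv$ are the effective divisors on $\Gm$. We regard $\varpi$ as a map to $\Dv$.

\subsection{Lemma}\label{action}
{\em a) Dilation in $x$ contracts $\Z^\alpha$ onto the locus $\mathcal Y^\alpha$ of points $(o,D)$ with $D$ supported on $x=0$. The restriction of $\varpi$ to $\mathcal Y^\alpha$ is finite and injective.

b) Let $S$ be a smooth variety and $b:S\to\Iw_-$ a morphism. The automorphism $\phi\mapsto b\phi$ of $S\times\oZ^\alpha$ extends to $S\times\Z^\alpha$, and $b(\phi,D)=(b\phi,D)$.}

\medskip
{\em Proof.} A based quasimap is given by its Pl\"ucker vectors, which are polynomials in $x$ with prescribed leading terms. Let $A\subset\mathcal O(\Z^\alpha)$ be generated by the weight coordinates of the nonleading coefficients and by the coordinates of $\varpi$. For dilation in $x$, the former have positive degree and the latter have degree zero.

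Only finitely many Pl\"ucker coordinates are needed in \ref{facts}a). Hence for $l\gg0$ the dilation $(c^lx,cy)$ contracts $\Z^\alpha$ to a point. The subalgebra $A$ is graded for this action. By \ref{facts}b),c), the only common zero of its generators is the vertex. So $\mathcal O(\Z^\alpha)$ is finite over $A$. Therefore the grading by dilation in $x$ is nonnegative, and its degree zero part is finite over $\mathcal O(\operatorname{Sym}^a\A^1)$. The fixed points are read off from \ref{facts}b). This proves a).

The group $\Iw_-$ acts linearly on the Pl\"ucker coefficients. It preserves $\varpi$, because over $\PP^1_x\times\A^1_y$ it only changes the framing of the bundle. Thus $b^{\pm1}$ preserve $\mathcal O(S)\otimes A$, and hence its integral closure $\mathcal O(S\times\Z^\alpha)$ in the function field (we may take $S$ affine and connected).

It follows also that $b(\phi,D)=(b\phi,D')$, where $D'$ has the same two projections as $D$. There are finitely many such $D'$, and each defines a closed condition on $b$. Since $\Iw_-$ is connected, $D'=D$. $\Box$

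\subsection{}\label{spread}
We will need finite ground fields, which are not considered in \cite{BFG}. Fix $\alpha$. The spaces $\oZ^\beta$ are of finite type over $\mathbb Z$. Choose a finitely generated regular ring $R\subset\mathbb C$ over which \ref{facts}a)--d) and \ref{action}a) spread out for all $\beta\le\alpha$. We may assume that the $\Z^\beta$ are flat, with normal fibers in which $\oZ^\beta$ is dense, and that $(|\alpha|+1)!$ is invertible in $R$.

The automorphisms of \ref{action}b), for $S$ smooth over $\mathbb Z$, and the $\mathbf N$-valued functions of \ref{facts}d) then extend over $R$ without further localization. Indeed, each is a map from a normal scheme to an affine one, defined on the generic fiber and on a fiberwise dense open set. The identities between them persist by flatness.

In the rest of this section the ground field $k$ is either $\mathbb C$ or a finite field receiving a homomorphism from $R$.

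\subsection{Definition}
Let $\oZ^\alpha_{v,w}=\{(\sigma,\phi)\in\F_v\times\oZ^\alpha:\ [\sigma\phi(0)]=w\}$, and let $\Z^\alpha_{v,w}$ be its closure in $\F_v\times\Z^\alpha$. In particular, $\Z^\alpha_w=\Z^\alpha_{1,w}$ is the closure of the Schubert stratum $\{\phi(0)\in\X^w\}$.

Let $\I^\alpha_{v,w}$ be the IC complex of $\Z^\alpha_{v,w}$ with coefficients in $\ol{\mathbb Q}_l$. We normalize it to be the constant sheaf in degree 0 on the smooth locus, and extend it by zero to $\F_v\times\Z^\alpha$. We write $\I^\alpha=\I^\alpha_{1,1}$.

\subsection{Lemma}\label{general}
{\em Given $\mathsf x_1,\dots,\mathsf x_m\in\X(\ol k)$ with $m<\#k$, there is $b\in\Iw_-(k)$ such that all $b\mathsf x_j$ lie in $\X^1$.}

\medskip
{\em Proof.} This is Tits' argument for a common opposite chamber. On a line of type $i$ in $\F$, the function $\sigma\mapsto[\sigma\mathsf x]$ takes two values $u'<s_iu'$, and it takes the larger one at a single point. Suppose that $\sigma\in\F(k)$ satisfies $[\sigma\mathsf x]=1$ for $\mathsf x=o,\mathsf x_1,\dots,\mathsf x_{j-1}$, while $u=[\sigma\mathsf x_j]\ne1$. Choose $i$ with $s_iu<u$. Move $\sigma$ along its line of type $i$, avoiding at most $j+1$ points. This preserves the previous conditions and shortens $u$. Starting from $\dot1$, we reach $\sigma$ satisfying all the conditions. As $[\sigma o]=1$, we have $\sigma=\dot1b$ with $b\in\Iw_-(k)$. $\Box$

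\subsection{Proposition}\label{local}
{\em a) $\oZ^\alpha_{v,w}$ is empty or smooth of pure dimension $2|\alpha|+\ell(v)-\ell(w)$.

b) Let $(\sigma,\phi,D)$ be a $k$-point of $\F_v\times\Z^\alpha$, and let $u=[\sigma\phi(0)]$. Write $D=D_0+D'$, where $D_0$ is the part on the line $x=0$, and let $\beta,\beta'$ be the degrees of $D_0,D'$. Then, compatibly with Frobenius if $k$ is finite,}
$$
(\I^\alpha_{v,w})_{(\sigma,\phi,D)}\simeq(\I^\beta_{u,w})_{(\dot u,o,D_0)}\otimes(\I^{\beta'})_{(o,D')}.
$$

{\em Proof.} The scheme $S=\F_v\times_\M\F_{v'}=\{(\sigma,\sigma',b):\sigma'b=\sigma\}$ is smooth over both factors. By Lemma~\ref{action}, the formulas $(\sigma,\xi)$ and $(\sigma',b\xi)$ define smooth maps from $S\times\Z^\alpha$ to $\F_v\times\Z^\alpha$ and $\F_{v'}\times\Z^\alpha$. The two induced maps $S\times\oZ^\alpha\to\M$ agree. So the preimages of $\Z^\alpha_{v,w}$ and $\Z^\alpha_{v',w}$ coincide, and the stalk does not change under the move
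\begin{equation}\label{move}
(\sigma,\phi,D)\mapsto(\sigma b^{-1},b\phi,D),\qquad b\in\Iw_-(k).
\end{equation}
By Lemma~\ref{general} we may assume that $\phi(x)\in\X^1$ for $x=0$ and for all $x$ in the projection of $D$. Write $\phi(0)=no$ with $n\in\mathbf N$.

The map $\F_v\to\M$, $\sigma\mapsto\sigma\phi(0)$, is smooth, since $n$ acts on $\F_v$ by an automorphism. Hence $\F_v\times\oZ^\alpha\to\M$ is smooth, which gives a).

For b) we have $(\phi,D)=(\phi,D')*(o,D_0)$. Let $V\subset\Z^{\alpha-\beta}\times\Z^\beta$ be the open set where $\pi(\xi')$ misses both $\pi(\xi'')$ and $0$. On $V$ the function $\mathsf n=(n_{\xi'*\xi''}n_{\xi''}^{-1})(0)$ is regular. For genuine maps we have $(\xi'*\xi'')(0)=\mathsf n\,\xi''(0)$. So the automorphism $\sigma\mapsto\sigma\mathsf n$ of $\F_v\times V$ identifies the preimage of $\Z^\alpha_{v,w}$ with an open part of $\Z^{\alpha-\beta}\times\Z^\beta_{v,w}$. Our stalk is therefore
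$$
(\I^\beta_{v,w})_{(\sigma n,o,D_0)}\otimes(\I^{\alpha-\beta})_{(\phi,D')}.
$$
Since $[\sigma no]=u$, a move \eqref{move} takes $(\sigma n,o,D_0)$ to $(\dot u,o,D_0)$. Finally, $(\phi,D')=\phi*(o,D')$, and $\phi$ is a smooth point. $\Box$

\subsection{}\label{contr}
Let $\K^\alpha_{v,w}$ be the restriction of $\I^\alpha_{v,w}$ to $\{\dot v\}\times\mathcal Y^\alpha$. By Lemma~\ref{action}a) we may regard it as a complex on $\Dv$. Put $d=2|\alpha|+\ell(v)-\ell(w)$.

\medskip
{\bf Lemma.} {\em Let $k$ be finite. The complex $\K^\alpha_{v,w}$ is pure of weight $0$, and its Verdier dual is $\varpi_!\I^\alpha_{v,w}[2d](d)$. Unless $(\alpha,v)=(0,w)$, it lies in perverse degrees $<d$.}

\medskip
{\em Proof.} The variety $\Z^\alpha_{v,w}$ and the map $\varpi$ are invariant under dilation in $x$ and under $T$, acting by $(\sigma t^{-1},t\xi)$. The weights of $T$ on $\F_v$ are the linear parts of the affine roots that are positive on one given alcove and negative on another. So they lie in an open half-space, and some cocharacter of $T$ contracts $\F_v$ to $\dot v$.

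The torus $T$ fixes $\mathcal Y^\alpha$ pointwise. Hence this cocharacter, multiplied by a high power of the dilation, contracts $\F_v\times\Z^\alpha$ onto $\{\dot v\}\times\mathcal Y^\alpha$. Let $\iota$ be the embedding of this locus and $\rho$ the retraction. On equivariant complexes $\iota^*=\rho_*$ and $\iota^!=\rho_!$ \cite{Br}. This gives the first two claims.

The fixed locus misses $\oZ^\alpha_{v,w}$ unless $(\alpha,v)=(0,w)$. So the last claim is the support condition for IC. $\Box$

\section{Counting based maps}

\subsection{}\label{count}
In this section $k$ is any finite field, and $q$ is specialized to $\#k$. Functions on $W$ are viewed as $\Iw_+$-invariant functions on $\X(k)$. The algebra $\He$ acts on them faithfully by Hecke operators at $y=0$. We have
\begin{equation}\label{pairing}
(\ol{H_u}F)(o)=q^{-\ell(u)/2}F(u),\qquad
(H_vF)(o)=q^{-\ell(v)/2}\sum_{\sigma\in\F_v(k)}F([\sigma o]).
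\end{equation}
The first formula follows from $F(us_i)=(qT_i^{-1}F)(u)$ for $us_i>u$. In the second, both sides equal $q^{-\ell(v)/2}\sum_uR_{u,v}(q)F(u)$, with the ordinary $R$-polynomials.

Write $[E]$ for the basis element of the monoid ring of $\Dv(k)$ given by a divisor $E$. Define
$$
(\tilde\rr F)(\mathsf go)=\sum_\alpha\ \sum_{\phi\in\oZ^\alpha(k)}q^{-|\alpha|}z^\alpha\,[\varpi(\phi)]\,F(\mathsf g\phi(0)),\qquad \mathsf g\in G(k((y^{-1}))).
$$
Let $\rr$ be the same operator with every $[E]$ replaced by 1. We map $\Lambda$ to the monoid ring by the homomorphism $s_{(l)}(X_n)\mapsto\sum_{E\in\operatorname{Sym}^l\A^1(k)}[nE]$.

\medskip
{\bf Theorem.} {\em Under this specialization, $\tilde\rr\cdot\Exp((q-1)\kappa)=\Theta$.}

\medskip
The proof is given in \ref{euler}--\ref{residue}. It starts from the affine Gindikin--Karpelevich formula:
\begin{equation}\label{GK}
\begin{split}
\Gamma&:=\sum_\alpha q^{-|\alpha|}z^\alpha\,\#\{\phi\in\oZ^\alpha(k):\pi(\phi)=\alpha\cdot0\}\\
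&=\Exp\Bigl((1-q^{-1})\Bigl[\zeta^++\zeta^-+\sum_n(r_n-m_n)p^n\Bigr]\Bigr).
\end{split}
\end{equation}
In this form it is the formula of \cite{BFK}: $r_n$ is the multiplicity of $n\delta$, and $m_n$ is the sum of $q^{-e}$ over the generalized exponents $e$ of $\chi_n$. The proof there is conditional on \cite{BFG} in positive characteristic. An unconditional proof is in \cite{BGKP}; it uses Macdonald's formula \cite{BKP,BPGR} and the constant term identity \cite{Mac,C1}.

\subsection{}\label{euler}
Put $L_n=(1-q^{-1})(\chi_n-m_n)$.

\medskip
{\bf Lemma.} {\em The coefficients of $\rr$ lie in the Hecke algebra, and}
$$\tilde\rr=\rr\cdot\Exp\Bigl(\sum_n(X_n-q)L_np^n\Bigr).$$

{\em Proof.} Off the horizontal lines in $\varpi(\phi)$, the framing along $x=\infty$ extends uniquely to a trivialization of the bundle. By Beauville--Laszlo gluing, $\phi$ therefore amounts to independent local data at the closed points $c\in\A^1_y$. A datum at $c$ is a bundle on $\PP^1_x\times\operatorname{Spec}\widehat{\mathcal O}_c$, framed along $x=\infty$ and trivial on the generic fiber. At $c=0$ it also includes the parabolic structure. Degrees add.

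Restricting a datum to $x=0$ gives a point of the affine Grassmannian at $c$, or of the affine flag variety if $c=0$. This is equivariant for changes of framing. Hence
$$\tilde\rr=\rr^{(0)}\prod_{c\ne0}Z_c.$$
Here $\rr^{(0)}$ is a series of Iwahori Hecke operators at $0$, and $Z_c$ is a series in $p^{\deg c}[c]$ of spherical Hecke operators at $c$. We define $Z_0$ in the same way as $Z_c$, without the parabolic structure.

To compute $Z_0$, exchange $x$ and $y$ in \eqref{GK}. A point counted by $\Gamma$ becomes a datum $\mathcal P$ at $0$ together with a $B_-$-reduction of $\mathcal P|_{x=0}$. Off $y=0$ this reduction is given by an arbitrary $n\in N[y^{-1}]$ with $n(\infty)=1$. Its degree $\mu\in Q$ labels the $N_-((y))$-orbit of $n^{-1}\mathcal P|_{x=0}$ in the affine Grassmannian. The function $\varphi=q^{-|\mu|}z^\mu$ is the spherical vector of the universal principal series, and $\Gamma=\sum_n(Z_0\varphi)(n^{-1})$. So the Satake transform of $Z_0$ is the quotient of $\Gamma$ by its part with $a=0$. With $z^\mu$ renamed $Y^\mu$, this is $\Exp(\sum L_np^n)$. The same holds for $Z_c$ over its residue field.

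A spherical operator at $c$ with Satake transform $f(Y)=f(Y^{-1})$ acts on our functions as the central element $f(Y^{\deg c})\in\He$. We recall why. It suffices to consider finitely supported functions on $\M(k)$. The two operators agree on pseudo-Eisenstein series, by the Satake and Bernstein isomorphisms, and both commute with $\He$. The pseudo-Eisenstein series of $B$-bundles of degree zero is a multiple of the characteristic function of $w_0$. This function generates the finitely supported ones over $\He$.

Multiplying the Euler factors, we obtain
\begin{equation}\label{Z}
\prod_{c\ne0}Z_c=\Exp\Bigl(\sum_n(X_n-1)L_np^n\Bigr).
\end{equation}
Replacing every $[E]$ by 1 replaces $X_n$ by $q$. $\Box$

\subsection{}\label{fe}
Put $g(z)=(1-z)^2/\bigl((1-qz)(1-q^{-1}z)\bigr)$. In the notation of \ref{psi}, let $\Phi_w=\prod_jg(z^{\beta_j})\Psi_w$, and let $\Phi_+=\Exp((q-2+q^{-1})\zeta^+)\Psi_+$ be the limit of $\Phi_{t_\lambda}$.

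\medskip
{\bf Proposition.} {\em For every $w\in W$ we have $\Phi_w^{-1}\rr=\T_w(\rr\,\ol\Psi_{w^{-1}})$.}

\medskip
{\em Proof.} Suppose the claim is known for $w$ and for $s_i$, where $s_iw>w$. By \eqref{cocycle},
$$
\T_{s_iw}(\rr\,\ol\Psi_{(s_iw)^{-1}})=\T_{s_i}(\Phi_w^{-1}\cdot\rr\,\ol\Psi_{s_i})=\T_{s_i}(\Phi_w)^{-1}\Phi_{s_i}^{-1}\rr=\Phi_{s_iw}^{-1}\rr .
$$
So we may take $w=s_i$. Write $z=z^{\alpha_i}$, $H=H_i$ and $J=H-zH^{-1}$. Then $J\ol J=(1-qz)(1-q^{-1}z)$, and $\Phi_{s_i}^{-1}=\ol\Psi_{s_i}=H\ol J/(1-z)$. We have to show that the substitution $z^\alpha\mapsto z^{s_i\alpha}$ exchanges $\frac{\ol J}{1-z}\rr$ and $\rr\frac{\ol J}{1-z}$.

The kernel of $\rr$ counts maps $\PP^1\to\X$ with given values at $\infty$ and $0$. Group these maps according to their composition $\psi$ with the $\PP^1$-bundle $\X\to\X_i$ of type $i$. We have $\psi^*\X\simeq\PP(\mathcal O\oplus\mathcal O(m))$ with $m\ge0$. Let $\gamma$ be the smallest degree of a section; then $s_i\gamma=\gamma+m\alpha_i$. The contribution of $\psi$ is $q^{-|\gamma|}z^\gamma E_m(z)$, where $E_m$ is an operator from functions on the fiber at $0$ to functions on the fiber at $\infty$. It suffices to show that $\frac{\ol J}{1-z}E_m$ and $E_m\frac{\ol J}{1-z}$ are polynomials exchanged by $f(z)\mapsto z^mf(z^{-1})$.

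Give a pole of order $j$ the weight $(z/q)^j$. Then the sum over all polar parts at one rational point is $(1-q^{-1}z)/(1-z)$. The sum over all polar parts on $\A^1$ is $(1-z)/(1-qz)$, and on $\Gm$ it is $g(z)$.

Let $m=0$. By $PGL_2$-invariance, $E_0=e_0+e_1T_i$ with scalars $e_0,e_1$. Counting rational functions that vanish at $\infty$ gives $e_0+qe_1=(1-z)/(1-qz)$. Counting those that are also regular at $0$ gives $e_0+(q-1)e_1=g(z)$. Hence $E_0=(1-z)(1-zH^2)^{-1}$, and both our expressions equal $H^{-1}$.

Let $m\ge1$. The minimal section is unique. It marks a point $*$ in each fiber and contributes the matrix unit $\Pi$ at $(*,*)$. The other sections are the rational sections of $\mathcal O(m)$. Their polar parts are arbitrary, and $H^0(\mathcal O(m))$ maps onto the sum of the fibers at $0$ and $\infty$. So they contribute $(z/q)^mq^{m-1}g(z)\,\eta\otimes\eta$, where $\eta(*)=(q-1)z/(1-z)$ and $\eta=1$ elsewhere. The function $\eta$ is the result of applying $q^{1/2}J/(1-z)$ to the characteristic function of $*$. Therefore $E_m=\Pi+z^mJ\Pi J/(J\ol J)$, and our two expressions are
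$$
\frac{\ol J\Pi+z^m\Pi J}{1-z}\qquad\text{and}\qquad\frac{\Pi\ol J+z^mJ\Pi}{1-z}.
$$
They are polynomials, since $J(1)=-\ol J(1)$ is a scalar. They are exchanged, since $\ol J(z)=-zJ(z^{-1})$. $\Box$

\subsection{Corollary}\label{middle}
{\em $\rr=\Phi_+M\ol\Psi_-^{\,-1}$, where $M=1+\cdots$ is a series in $p$ whose coefficients are Laurent polynomials in $Y$.}

\medskip
{\em Proof.} Define $M$ by this equality. Let $t$ be a strictly dominant translation. By \eqref{cocycle}, $\Phi_+=\Phi_t\T_t(\Phi_+)$ and $\ol\Psi_-=\ol\Psi_{t^{-1}}\T_t^{-1}(\ol\Psi_-)$. Hence
$$
\T_t(M)=\T_t(\Phi_+)^{-1}\cdot\T_t(\rr\,\ol\Psi_{t^{-1}})\cdot\ol\Psi_-=\T_t(\Phi_+)^{-1}\Phi_t^{-1}\rr\,\ol\Psi_-=M.
$$
So the support of $M$ is a subset of $\N[I]$ stable under all such $t^{\pm1}$. It must lie in $\N\delta$. The coefficients of $M$ then commute with all $Y^\lambda$, and the Bernstein subalgebra is its own centralizer. $\Box$

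\subsection{}\label{szego}
Let $\ee$ be the idempotent of the trivial character of the finite Hecke algebra. Let $\varepsilon_\pm$ be the substitution $z^{\mu+a\delta}\mapsto q^{\pm|\mu|}p^a$, $\mu\in Q$. It applies to series such as $\Psi_-$, in which only finitely many $\mu$ occur for each $a$.

\medskip
{\bf Lemma.}
\begin{align*}
\ee\,\varepsilon_-(\T_{w_0}\Psi_-)&=\ee\Exp\Bigl((1-q^{-1})\sum_n\chi_n^-p^n\Bigr),\\
\ee\,\varepsilon_-(\ol\Psi_-)&=\ee\Exp\Bigl((1-q)\sum_n\chi_n^+p^n\Bigr).
\end{align*}

{\em Proof.} This is an asymptotic formula for Macdonald polynomials of a known kind, cf.\ \cite{C2}. Let $q$ be an indeterminate. Put
$$
\Delta_\pm=\prod_{\gamma+n\delta\in\R^\pm}\frac{1-Y^\gamma p^n}{1-q^{-1}Y^\gamma p^n}.
$$
For strictly dominant $\lambda$, the nonsymmetric Macdonald polynomial with parameters $(p,q^{-1})$ has the form $\mathsf E_\lambda=Y^\lambda+\sum c_\mu Y^\mu$. The sum is over the $\mu$ whose dominant conjugate is less than $\lambda$. For all these $\mu$, the constant term of $\mathsf E_\lambda Y^{-\mu}\Delta_+\Delta_-$ vanishes. The construction of $\mathsf E_\lambda$ by intertwiners \cite{C1,RY} reads
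$$\ee\,\mathsf E_\lambda=\ee H_{w_0}\,\varepsilon_+(\tau_{w_0t_\lambda}).$$
(Right multiplication by $H_i^{-1}$ on $\ee\He$ is the operator $T_i^\vee$ of \cite{RY}, with $t=q^{-1}$ and $X=Y$.)

Thus $\ee\,\varepsilon_-(\T_{w_0}\Psi_{w_0t_\lambda})=\ee\,\mathsf E_\lambda Y^{-\lambda}$. So $\mathsf E_\lambda Y^{-\lambda}$ has a $p$-adic limit $\mathsf E$. Modulo any power of $p$, the product $\mathsf E\Delta_-$ is 1 plus a finite combination of $Y^{-\gamma}$ with $\gamma>0$. By orthogonality, no such $Y^{-\gamma}$ occurs in $\mathsf E\Delta_-\Delta_+$. But a lowest term of $\mathsf E\Delta_-$ survives multiplication by $\Delta_+$. Hence $\mathsf E\Delta_-=1$, which is the first formula.

The second follows by applying the bar involution and using the formula for $\ol{Y^\lambda}$ in \ref{not}. $\Box$

\subsection{}\label{residue}
It remains to find $M$. We have $\ee\Phi_{w_0}=\omega\ee$, where $\omega=\prod_\gamma\frac{1-z^\gamma}{1-qz^\gamma}$ and $\gamma$ runs over the positive coroots of $G$. By Corollary~\ref{middle}, $\varepsilon_-$ applies to $\omega^{-1}\ee\rr$. We claim that
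\begin{equation}\label{res}
\varepsilon_-(\omega^{-1}\ee\rr)=\ee\Exp\Bigl(q\sum_nL_np^n\Bigr).
\end{equation}

The operator $\ee$ averages over the flag at $(x,y)=(\infty,0)$. Fix the framed bundle on the surface and the flag at $(0,0)$; for each $c_2$ there are finitely many choices. What remains in $\ee\rr$ is the sum of $q^{-|\mu|}z^\mu$ over the reductions along $y=0$ passing through the fixed flag, where $\mu$ is the degree.

This sum is a value of a Borel Eisenstein series for $G$ over $k(x)$. Its iterated residue at $z^{\alpha_i}=q^{-1}$, $i\in I_f$, is a constant automorphic function \cite{H,MW}. For the trivial bundle the sum equals $\omega$, by the part $a=0$ of Corollary~\ref{middle}. Hence every such sum, divided by $\omega$, takes the value 1 at that point. The left side of \eqref{res} is therefore the product of the $Z_c$ over all closed points of $\A^1$, with $[E]=1$, times $\ee$. Now \eqref{res} follows from \eqref{Z} and the formula for $Z_0$.

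Multiply \eqref{res} on the right by $\varepsilon_-(\ol\Psi_-)$, and use $\Psi_+=\Psi_{w_0}\T_{w_0}(\Psi_-)$ and Lemma~\ref{szego}. The $L_n$ are central and $f\mapsto\ee f(Y)$ is injective, so
$$
M=\Exp\Bigl(\sum_n\bigl[qL_n+(1-q)\chi_n^+-(1-q^{-1})\chi_n^--(q-2+q^{-1})\nu_n\bigr]p^n\Bigr).
$$
Insert this in Corollary~\ref{middle} and Lemma~\ref{euler}, and multiply by $\Exp((q-1)\kappa)$. The terms containing $\nu_n$ and $m_n$ cancel, and we obtain Definition~\ref{theta}. Theorem~\ref{count} is proved. $\Box$

\section{IC stalks}

\subsection{}
Let $\bl$ be a multipartition and $l_n=|\lambda^{(n)}|$. Consider the finite map $\prod_n\A^{l_n}\to\Dv$ given by $(y_{n,j})\mapsto\sum n\cdot y_{n,j}$. The group $\prod_nS_{l_n}$ acts on the direct image of the constant sheaf. Let $\mathcal S_\bl$ be the multiplicity sheaf of the irreducible representation $\bl$. The complexes $\mathcal S_\bl[|\bl|]$ are pairwise nonisomorphic simple perverse sheaves.

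Let $k$ be finite, as in \ref{spread}. Consider the Grothendieck group of mixed sheaves on $\Dv$, with $q^{1/2}$ adjoined, where $q$ is the twist $(-1)$. It is a ring under addition of divisors. The assignment $s_\bl\mapsto[\mathcal S_\bl]$ embeds $\Lambda[q^{\pm1/2}]$ in it as a subring. Degree corresponds to the weight of simple perverse sheaves, and the bar involution to Verdier duality. Taking traces of Frobenius gives the specialization of \ref{count}. A class is determined by its trace functions over all finite extensions of $k$.

\subsection{Theorem}\label{main}
{\em Let $\alpha\in\N[I]$, $v,w\in W$ and $d=2|\alpha|+\ell(v)-\ell(w)$.

a) We have $q^{d/2}P^\alpha_{v,w}=\sum_{j\ge0,\,\bl}c_{j,\bl}\,q^js_\bl$ with nonnegative integers $c_{j,\bl}$. Over $\mathbb C$ and over $\ol k$,
$$
\K^\alpha_{v,w}\simeq\bigoplus_{j,\bl}\mathcal S_\bl[-2j]^{\oplus c_{j,\bl}}.
$$
Over $k$ this complex is pure of weight $0$, and its class is $q^{d/2}P^\alpha_{v,w}$.

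b) Let $(\phi,D)$ be a geometric point of $\Z^\alpha$ with $\phi(0)\in\X^u$. Let $D_c$ be the part of $D$ on the line $x=c$, and $\beta_c$ its degree. The IC stalk of $\Z^\alpha_w$ at this point is
$$
(\K^{\beta_0}_{u,w})_{\varpi(D_0)}\otimes\bigotimes_{c\ne0}(\K^{\beta_c}_{1,1})_{\varpi(D_c)}.
$$
It vanishes in odd degrees. At a $k$-point, the eigenvalues of Frobenius in degree $2j$ are $q^j$ times roots of unity. If $D=\beta\cdot(0,0)$, then
$$\sum_j\dim H^{2j}\cdot q^j=q^{|\beta|+(\ell(u)-\ell(w))/2}P^\beta_{u,w}\big|_{X_n=1}.$$

c) $P_{1,1}=\Exp(\kappa)$ and $\ol{P_{v,w}}=\sum_u\Theta_{v,u}P_{u,w}$.}

\medskip
The proof is given in \ref{dual}--\ref{end}. All series there are truncated to degrees $\le\alpha$.

\subsection{}\label{dual}
Put $K^\alpha_{v,w}=q^{-d/2}[\K^\alpha_{v,w}]$ and $K_{v,w}=\sum_\beta K^\beta_{v,w}z^\beta$. By Lemma~\ref{contr}, $\ol{K^\alpha_{v,w}}=q^{-d/2}[\varpi_!\I^\alpha_{v,w}]$. We compute its trace function by summing over the $k$-points $(\sigma,\phi,D_0+D')$, using Proposition~\ref{local}.

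The sum over $D_0$ gives $F([\sigma\phi(0)])$, where $F(u)=q^{\ell(u)/2}K_{u,w}$. The sum over $D'$ gives the factor
$$
\mathcal E=\sum_{D'}q^{-|\deg D'|}z^{\deg D'}\operatorname{tr}\bigl(\mathrm{Fr},\I^{\deg D'}_{(o,D')}\bigr)[\varpi(D')],
$$
where $D'$ runs over the rational defects supported off $x=0$. The sum over $\phi$ is the operator $\tilde\rr$, and the sum over $\sigma$ is given by \eqref{pairing}. So, as trace functions,
\begin{equation}\label{duality}
\ol{K_{v,w}}=\mathcal E\cdot(H_v\tilde\rr F)(o).
\end{equation}

\subsection{Lemma}\label{simple}
{\em $K_{1,1}=\Exp(\kappa)$ and $\mathcal E=\Exp((q-1)\kappa)$.}

\medskip
This is the finite field form of the formula of \cite{BFG}. We obtain it by reversing the argument of \cite{BFK}.

\medskip
{\em Proof.} By factorization and invariance under translation in $x$, the series $\mathcal E$ is a product over the closed points $c$ of $\Gm\subset\A^1_x$. The factor at $c$ is the trace function of $K_{1,1}$ over the residue field of $c$, with $z^\beta$ replaced by $z^{\beta\deg c}$ and each divisor replaced by the sum of its conjugates. Applied to $\Exp(\kappa)$, this Euler product gives $\Exp((q-1)\kappa)$.

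Suppose that $K_{1,1}$ agrees with $\Exp(\kappa)$ in all degrees $<\beta$, where $\beta\ne0$. Let $\epsilon$ be their difference in degree $\beta$. Then $\mathcal E$ agrees with $\Exp((q-1)\kappa)$ below $\beta$ and differs from it by $(q-1)\epsilon$ in degree $\beta$.

For $w=1$ we have $\Z^\beta_{u,1}=\F_u\times\Z^\beta$. So $F$ is the constant function $K_{1,1}$, on which $\He$ acts by the trivial character. Comparing \eqref{duality} with Theorem~\ref{count} and \eqref{triv}, we get $\ol\epsilon=q\epsilon$.

The center of mass of $\pi$ gives a splitting $\Z^\beta\simeq\A^1\times\Z'$, and $\mathcal Y^\beta$ is nowhere dense in $\{0\}\times\Z'$. By purity, $K^\beta_{1,1}$ therefore has weights $\le-2$. By \ref{kappa} the same is true of $\epsilon$. Thus $q\epsilon$ has weights $\le0$, while $\ol\epsilon$ has weights $\ge2$. Hence $\epsilon=0$. $\Box$

\subsection{}\label{end}
By Lemma~\ref{simple} and Theorem~\ref{count}, $\mathcal E\tilde\rr=\Theta$. So \eqref{duality} and \eqref{pairing} give $\ol{K_{v,w}}=\sum_u\Theta_{v,u}K_{u,w}$. This holds over all finite extensions of $k$, and hence in the Grothendieck group. Equivalently,
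$$
\ol{K^\alpha_{v,w}}-K^\alpha_{v,w}=\sum_{(\gamma,u)\ne(0,v)}\Theta^\gamma_{v,u}K^{\alpha-\gamma}_{u,w}.
$$
Clearly $K^0_{w,w}=1$. In all other cases Lemma~\ref{contr} shows that $K^\alpha_{v,w}$ has negative weights, so its dual has positive weights. Comparing with Definition~\ref{P}, we get $K^\alpha_{v,w}=P^\alpha_{v,w}$ by induction. This proves c).

By \eqref{parity} we can write $[\K^\alpha_{v,w}]=\sum c_{j,\bl}q^js_\bl$ with integers $j$. The sheaf ${}^pH^m\K^\alpha_{v,w}$ is pure of weight $m$, so different $m$ cannot cancel. Its constituents are therefore the $\mathcal S_\bl[|\bl|](-j)$ with $2j+|\bl|=m$, with multiplicities $c_{j,\bl}$. In particular $c_{j,\bl}\ge0$.

Over $\ol k$ a pure complex is the sum of its shifted simple perverse constituents \cite[5.3.8, 5.4.5]{BBD}. This gives the decomposition in a), with $j\ge0$ because $\I^\alpha_{v,w}$ lives in nonnegative degrees. It passes to $\mathbb C$ by \cite[\S6]{BBD}, after enlarging $R$ for the given $\alpha,v,w$.

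The tensor product formula in b) follows from Proposition~\ref{local} and factorization. The stalks of $\mathcal S_\bl$ lie in degree 0, and Frobenius acts on them with finite order. The stalk at the origin has dimension $s_\bl|_{X_n=1}$. This completes the proof of Theorem~\ref{main}. $\Box$

\subsection{}\label{naive}
By \eqref{pairing}, the coefficient of $z^\alpha\ol{H_w}$ in $H_v\rr$ is $q^{-d/2}\#\oZ^\alpha_{v,w}(k)$. By Theorem~\ref{count} it is a Laurent polynomial in $q^{1/2}$. These coefficients are the obvious candidates for generic $R$-polynomials. The following shows that they do not suffice.

\medskip
{\bf Corollary.} {\em The map $h\mapsto\ol h\,\Theta$ is an involution. There is no scalar series $f\in\mathbb Q(q^{1/2})[[z]]$ for which $h\mapsto\ol h\,f\rr$ is an involution.}

\medskip
{\em Proof.} The matrix $(P_{v,w})$ is invertible, so \ref{main}c) implies $\ol\Theta\Theta=1$. Let $\Theta(1)$ and $\Theta(q)$ be the specializations $X_n=1$ and $X_n=q$. Up to a scalar series, $\rr$ equals $\Theta(q)$. Since $\ol{X_n}=q^{-1}X_n$, we have $\ol{\Theta(q)}=\Theta(1)^{-1}$. Therefore
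$$
\ol{\Theta(q)}\,\Theta(q)=\Exp\Bigl((q-2+q^{-1})\sum_n\chi_np^n\Bigr),
$$
which is not a scalar. $\Box$

\subsection{Example}
Let $G=SL_2$ and $w=s_0$. The recursion gives $P^{\alpha_0}_{1,w}=q^{-1/2}$, $P^{\alpha_1}_{1,w}=0$ and $P^{\alpha_0}_{s_1,w}=P^{\alpha_1}_{s_0,w}=q^{-1}$. For $(\alpha,v)=(\delta,1)$ the sum in \ref{P} equals $(q^{1/2}-q^{-1/2})(1+(1+q^{-1})X_1)$. Hence
$$q^{3/2}P^\delta_{1,s_0}=X_1+q.$$
This can be checked directly. By \cite{FR}, $\Z^\delta$ is the hypersurface $u_0u_1=y(x_0-x_1)^2$. The Schubert variety is its section $x_0=0$, the toric threefold $u_0u_1=yx_1^2$. Along the $y$-axis its IC stalks have Poincar\'e polynomial $1$ for $y\ne0$, and $1+q$ at the origin.

\end{document}
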